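# Big Ramsey degrees of free amalgamation classes with higher arity or infinitely many constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** Balko, Chodounský, Dobrinen, Hubička, Konečný, Vena and Zucker proved that finitely constrained binary free amalgamation classes have computable big Ramsey degrees and strong big Ramsey structures. We extend both conclusions to every arity $r$, for classes defined by finitely many $r$-irreducible constraints. These include all classes of clique-free uniform hypergraphs. For infinitely many such constraints we determine exactly when the big Ramsey degrees are finite. This covers every free amalgamation class in a finite binary language and disproves a conjecture of those authors.

## 1. Introduction

Fix $r\ge2$ and a finite relational language $L$ with arities at most $r$. We view a structure as a vertex set with a set of *facts* $R(v_1,\dots,v_k)$. The *support* of a fact is its set of entries, and an *edge* is the support of a fact. Embeddings are induced, types are quantifier-free, and $[k]=\{1,\dots,k\}$.

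A structure is *$r$-irreducible* if every set of at least $2$ and at most $r$ vertices is contained in an edge. For $r=2$ this is ordinary irreducibility.

Throughout, $\mathcal F$ is a set of finite $r$-irreducible structures, and $\mathcal K=\mathrm{Forb}(\mathcal F)$ is the class of finite structures embedding no member of $\mathcal F$. We assume that $\mathcal K$ has a nonempty member. It is a free amalgamation class, and $K$ denotes its Fraïssé limit. Every free amalgamation class in a finite binary language has this form with $r=2$.

The *big Ramsey degree* $\mathrm{BRD}(A)$ of $A\in\mathcal K$ is the least $t\le\infty$ such that every finite colouring of $\mathrm{Emb}(A,K)$ takes at most $t$ values on some copy of $K$ in $K$.

An expansion $K^*$ of $K$ colours each embedding $A\to K$ by the expansion of $A$ that it induces. It is a *big Ramsey structure* if, for every $A$, this colouring has exactly $\mathrm{BRD}(A)<\infty$ colours and all of them occur in every copy of $K$. It is *strong* if, for every finite substructure $A^*$ of $K^*$, every 2-colouring of $\mathrm{Emb}(A^*,K^*)$ is constant on a copy of $K^*$.

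### Previous results

**Binary languages, finite $\mathcal F$.** Dobrinen [6] proved that the Henson graphs have finite big Ramsey degrees, and Zucker [14] extended this to all finite $\mathcal F$. Balko et al. [2] characterized the degrees, gave an algorithm computing them, and constructed a strong big Ramsey structure in a finite language.

**Higher arity.** Finiteness is known for the generic 3-uniform hypergraph [3] and for unrestricted structures in general [4]. Hu [9] constructed big Ramsey structures for unrestricted structures, with a non-effective formula for the degrees. As reported in [9], Hubička, Konečný and Zucker have announced the exact degrees of the generic 3-uniform hypergraph.

With forbidden substructures, there are results on vertex colourings [5] and a Ramsey theorem for the special class of type-respecting embeddings [1]. Hu [9] also found a finitely constrained ternary free amalgamation class in which a vertex has infinite degree.

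**Infinite $\mathcal F$.** Sauer [12] gave binary examples with infinite degrees. Conjecture 6.2.1 of [2] asserts that some degree is infinite whenever $\mathcal F$ is an infinite family of irreducible structures, none of which embeds in another.

### New results

**Theorem A.** *Let $\mathcal F$ be a finite set of finite $r$-irreducible structures. Then $K$ has finite big Ramsey degrees and a strong big Ramsey structure in a finite relational language. There is an algorithm which computes $\mathrm{BRD}(A)$ from $L$, $r$, $\mathcal F$ and $A$.*

The case $r=2$ gives the two main theorems stated in the introduction of [2]. By [13], it also follows that $\mathrm{Aut}(K)$ has a metrizable universal completion flow.

Theorem A applies to $K_n^{(r)}$-free $r$-uniform hypergraphs for all $n>r$. Indeed, cliques are $r$-irreducible, and so are the minimal violations of symmetry or injectivity. To my knowledge, even finiteness was open for the tetrahedron-free 3-uniform hypergraph. Hu's example shows that "$r$-irreducible" cannot be weakened to "irreducible".

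For infinite $\mathcal F$ we need an invariant. A *cell* is a nonempty set with fewer than $r$ elements. Cells in an ordered set are listed increasingly.

A *test* for $d$-tuples is a pair $(B,\mu)$, where $B$ is a structure on some $[b]$ and $\mu$ is a size-preserving partial map from cells of $[b]$ to cells of $[d]$. Let $X\subseteq K$ be finite, and let $\bar a$ be a $d$-tuple of distinct vertices outside $X$. Then $\bar a$ *passes* the test over $X$ if there is an embedding $g:B\to K\setminus X$ such that, for every $e\in\operatorname{dom}\mu$, the tuples $(g(i))_{i\in e}$ and $(a_i)_{i\in\mu(e)}$ have the same type over $X$.

The *profile* of $\bar a$ over $X$ is the set of tests it passes. It depends only on the isomorphism type of $(X,\bar a)$. Let $\rho(d)$ be the number of profiles of $d$-tuples, as both $X$ and $\bar a$ vary. For $r=2$, profiles correspond to the members of the posets of ages in [2].

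**Theorem B.** *Let $\mathcal F$ be any set of finite $r$-irreducible structures.*

1. *The following are equivalent: $K$ has finite big Ramsey degrees; $K$ has a big Ramsey structure; $\rho(d)<\infty$ for all $d$.*
2. *$K$ has a big Ramsey structure in a finite relational language if and only if $\mathcal K=\mathrm{Forb}(\mathcal F_0)$ for some finite $\mathcal F_0\subseteq\mathcal F$.*

**Theorem C.** *In a language with two binary relations, there is an infinite family of finite irreducible structures, none embedding in another, such that $\mathrm{Forb}(\mathcal F)$ has finite big Ramsey degrees for every subfamily $\mathcal F$. Thus Conjecture 6.2.1 of [2] is false.*

The algorithm in Theorem A is a finite search. It does not give a description of the unavoidable patterns as explicit as the one in [2].

### Tools and credit

Besides basic Fraïssé theory, we use two results.

- **Evans–Hubička–Nešetřil** [7, Theorem 1.3], extending the Nešetřil–Rödl theorem. For any free amalgamation class of finite structures, in any language with relations and partial functions, the class of all linear orderings of its members has the Ramsey property.
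- **Ellis–Numakura** [8, Theorem 2.5]. A nonempty compact Hausdorff semigroup in which all maps $u\mapsto uv$ are continuous has an idempotent.

The main new ingredient is a family of ultrafilters that is both idempotent and coherent under restriction. It replaces the tree theorems, forcing arguments and envelopes of earlier proofs.

Idempotents are used in the manner of the Galvin–Glazer proof of Hindman's theorem. Recording changes of ages comes from [12, 14, 2]. We borrow the word "diary" from [2] for a more permissive notion. Our links are a version of the weak types of [1].

**Conventions.** The vertex set of $K$ is $\omega$, and $K_n$ is the substructure on $\{0,\dots,n-1\}$. Fix an upper bound $m$, with $1\le m\le\infty$, on the sizes of the members of $\mathcal F$. Take $m$ finite when $\mathcal F$ is finite.

## 2. States and coherent ultrafilters

A *sort system* is a finite linearly ordered set $I$ of *sorts*. Each $i\in I$ has a *size* $|i|\in[r-1]$ and, for every nonempty $u\subseteq[|i|]$, a *face* $i_u\in I$ of size $|u|$. For a cell $e$ in an ordered set, the face $e_u$ consists of the elements of $e$ in the positions $u$.

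A *pattern* over $I$ is a pair $P=(B,\lambda)$ such that:

- $B\in\mathcal K$ is linearly ordered and has at most $m$ vertices;
- $\lambda$ maps a family of cells of $B$, closed under nonempty subsets, to $I$;
- $\lambda$ preserves sizes, and $\lambda(e_u)=\lambda(e)_u$.

Cells in $\operatorname{dom}\lambda$ are *labelled*. Patterns are taken up to increasing isomorphism. A *state* is a pair $S=(I,\mathcal P)$, where $\mathcal P$ is a set of patterns over $I$ that contains all patterns without labels and is closed under deleting vertices.

A *link* of size $k$ over $X\in\mathcal K$ is a set of facts on $X\sqcup[k]$ whose supports contain $[k]$ and meet $X$. Suppose $t$ assigns to each sort $i$ a link of size $|i|$ over $X$. Let $X*_tP$ be the disjoint union of $X$ and $B$, with the link $t(\lambda(e))$ copied onto $X\cup e$ for each labelled cell $e$. We call $t$ a *realization* of $S$ over $X$ if $X*_tP\in\mathcal K$ for all $P\in\mathcal P$.

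**Observation 1.** *Let $F\subseteq X*_tP$ be $r$-irreducible and let $y\in F\cap X$. Then every cell $e$ of $F\cap B$ is contained in a labelled cell whose link mentions $y$. In particular, $e$ is labelled.*

Indeed, $e\cup\{y\}$ lies in an edge of $F$. This edge meets both $X$ and $B$, so it comes from a link.

Let $X\subseteq K$ be finite. An *$X$-configuration* $c=(Y,S,t)$ consists of:

- a finite ordered set $Y$ of new vertices, with a structure $X\cup Y\in\mathcal K$ extending $X$;
- a state $S=(I,\mathcal P)$;
- a realization $t$ of $S$ over $X\cup Y$.

A subset $Y_0\subseteq Y$ and a subset $I_0\subseteq I$ closed under faces determine a *subconfiguration*. It keeps the patterns whose labels all lie in $I_0$, and it restricts the links to $X\cup Y_0$. An *embedding* of $X$-configurations is an order-preserving isomorphism over $X$ onto a subconfiguration.

**Lemma 2.** *The $X$-configurations have the joint embedding property and the Ramsey property.*

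*Proof.* Forget the orders, and encode a configuration as a structure on $Y\sqcup I$ as follows.

- Unary predicates distinguish $Y$ and the sizes of the sorts.
- Faces are given by partial unary functions.
- Facts of $X\cup Y$ meeting $Y$ are recorded by relations on tuples from $Y$. Facts of $t(i)$ are recorded by relations on tuples $(i,\bar y)$. Entries from $X$ and $[|i|]$ are part of the relation symbol.
- Each pattern with labels is recorded by a relation on its tuple of labels. The pair $(B,\operatorname{dom}\lambda)$ is part of the symbol.

Substructures are then exactly subconfigurations. By the Evans–Hubička–Nešetřil theorem, applied to orders in which $Y$ precedes $I$, it suffices to prove free amalgamation, including over the empty configuration.

Let $c_1$ and $c_2$ intersect in $c_0$. In their free amalgam, $X\cup Y$ is the free amalgam of $X\cup Y_1$ and $X\cup Y_2$ over $X\cup Y_0$, so it lies in $\mathcal K$. The set of patterns is $\mathcal P_1\cup\mathcal P_2$. A sort $i\in I_0$ has link $t_1(i)\cup t_2(i)$, and every other sort keeps its link. We must show that this assignment $t$ is a realization.

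Suppose that $P=(B,\lambda)\in\mathcal P_1$ and that $(X\cup Y)*_tP$ contains a copy $F$ of a member of $\mathcal F$. Since $t_1$ is a realization, $F$ contains some $y\in Y_2\setminus Y_0$. No edge contains both $y$ and a vertex of $Y_1\setminus Y_0$, so $F$ avoids $Y_1\setminus Y_0$.

A sort of $I_1$ whose link mentions $y$ lies in $I_0$, as do its faces. By Observation 1, the restriction $P'$ of $P$ to $F\cap B$ has all its labels in $I_0$. Hence $P'\in\mathcal P_0\subseteq\mathcal P_2$. But $F$ is a substructure of $(X\cup Y_2)*_{t_2}P'$, a contradiction. The case $P\in\mathcal P_2$ is symmetric. ∎

Now let $X$ range over the finite initial segments of $K$. An *outcome* of an $X$-configuration $c=(Y,S,t)$ is a triple $o=(g,X',s)$ such that:

- $X'\supseteq X$ is a finite initial segment of $K$;
- $g:X\cup Y\to X'$ is an embedding fixing $X$ pointwise;
- $s$ is a realization of $S$ over $X'$ whose restriction to $g(X\cup Y)$ is the image of $t$ under $g$.

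The set $\Omega(c)$ of outcomes is nonempty. To see this, choose $g$ by the extension property, choose $X'$ containing its image, and let $s$ be the image of $t$ with no further facts. Then $X'*_sP$ is a free amalgam of $X'$ and $(X\cup Y)*_tP$, so it lies in $\mathcal K$.

An embedding $j:c_0\to c$ induces a restriction map $j^*:\Omega(c)\to\Omega(c_0)$.

An outcome $o=(g,X',s)$ gives the $X'$-configuration $c_o=(\emptyset,S,s)$. For $o'=(\mathrm{id},X'',s')\in\Omega(c_o)$, put $oo'=(g,X'',s')\in\Omega(c)$. This composition is associative and commutes with restriction.

**Lemma 3.** *There are ultrafilters $U_c$ on the sets $\Omega(c)$ with the following properties. Write $\lim_{o\to c}$ for the limit along $U_c$. For all finite-valued functions $\varphi$ and all embeddings $j:c_0\to c$,*
$$\lim_{o\to c}\varphi(j^*o)=\lim_{o\to c_0}\varphi(o),\tag{U1}$$
$$\lim_{o\to c}\ \lim_{o'\to c_o}\varphi(oo')=\lim_{o\to c}\varphi(o).\tag{U2}$$

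*Proof.* Configurations are rigid, so we may work with one from each isomorphism class. Let $\mathcal U\subseteq\prod_c\beta\Omega(c)$ be the set of families satisfying (U1). It is defined by the closed conditions
$$E\in U_{c_0}\iff (j^*)^{-1}E\in U_c\qquad(j:c_0\to c,\ E\subseteq\Omega(c_0)).$$

To show that $\mathcal U\neq\emptyset$, it suffices by compactness to satisfy finitely many of these conditions. Different sets $X$ can be treated separately. Choose embeddings $i_c:c\to c^+$ of all the configurations involved into a single configuration $c^+$.

Apply Lemma 2 repeatedly to obtain a configuration $c^{++}$ that is Ramsey for $c^+$ with respect to one 2-colouring for each condition. Fix $o\in\Omega(c^{++})$. For each condition, colour the embeddings $i:c_0\to c^{++}$ according to whether $i^*o\in E$. Let $h:c^+\to c^{++}$ be homogeneous for all these colourings, and let $U_c$ be the principal ultrafilter at $(hi_c)^*o$. The conditions hold because $hi_{c_0}$ and $hi_cj$ have the same colour.

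Define a product on $\mathcal U$ by
$$E\in(UV)_c\iff\bigl\{o:\{o':oo'\in E\}\in V_{c_o}\bigr\}\in U_c.$$
An embedding $j:c_0\to c$ induces an embedding of $(c_0)_{j^*o}$ into $c_o$, and restriction commutes with composition. Hence $UV\in\mathcal U$. The product is associative because composition is associative and $c_{oo'}=(c_o)_{o'}$.

For fixed $V$, $c$ and $E$, the defining condition asks whether one fixed set belongs to $U_c$. So $U\mapsto UV$ is continuous. The Ellis–Numakura lemma gives $U\in\mathcal U$ with $UU=U$, which is (U2). ∎

Fix such a family for the rest of the paper.

## 3. Diaries and a canonization theorem

Let $D$ be a structure on a subset of $\omega$ whose finite substructures lie in $\mathcal K$. A *stage* on $D$ is a triple $(Z,\preceq,\mathcal P)$ as follows.

- $Z$ is a final segment of $D$. Its vertices, and its cells, are called *live*.
- $\preceq$ is a total preorder on the cells of $Z$ with finitely many equivalence classes. Equivalent cells have the same size and equivalent corresponding faces. The classes $[e]$ therefore form a sort system $I$.
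- $S=(I,\mathcal P)$ is a state.

Write $xe$ for $\{x\}\cup e$. A pair of stages $(Z,\preceq,\mathcal P)$, $(Z',\preceq',\mathcal P')$ is a *step* if it satisfies the following four conditions. Brackets denote classes in the earlier stage.

**(D1)** $Z'\subseteq Z$ and $|Z\setminus Z'|\le1$. Moreover, $e\preceq'e'$ implies $e\preceq e'$. Thus inclusion of classes defines a map $\pi:I'\to I$.

**(D2)** If $(B,\lambda)\in\mathcal P'$, then $(B,\pi\lambda)\in\mathcal P$.

**(D3)** Suppose $Z\setminus Z'=\{x\}$ and $e,e'$ are $\preceq'$-equivalent. Then the increasing bijection $xe\to xe'$ carries the facts with support $xe$ onto those with support $xe'$. If $xe$ is a cell, then $[xe]=[xe']$.

**(D4)** If $Z\setminus Z'=\{x\}$ and $P\in\mathcal P'$ has fewer than $m$ vertices, then $P+x\in\mathcal P$.

Here $P+x$ is formed from $P=(B,\lambda)$ as follows. Add $x$ as a new least vertex, with the facts that $D$ has on $\{x\}$, and label it $[\{x\}]$. For each labelled cell $e$ of $B$, choose $\bar e\in\lambda(e)$. Relabel $e$ by $[\bar e]$, copy onto $xe$ the facts of $D$ with support $x\bar e$, and label $xe$ by $[x\bar e]$ if it is a cell. By (D1) and (D3), the choices do not matter.

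Repeating a stage is a step, called the *idle* step. A *diary* on $D$ is a sequence of stages $\Gamma_0,\Gamma_1,\dots$ joined by steps, with $Z_0=D$ and $\bigcap_nZ_n=\emptyset$.

A diary restricts to a diary on any $A\subseteq D$: keep the live cells of $A$, their preorder, and the patterns labelled by their classes. For finite $A$, the *shape* $\mathrm{sh}_\Gamma(A)$ consists of the structure $A$ and this restricted sequence, with consecutive repetitions deleted. It has finite length and is taken up to increasing isomorphism. It determines the shapes of all subsets of $A$.

The shape of an *embedding* is the shape of its image together with the order induced on its domain.

A stage is determined by which of the following *assertions* are true in it:

- $x$ is live;
- $e$ and $e'$ are live, and $e\preceq e'$;
- $\bar e_1,\dots,\bar e_l$ are live, and labelling given cells $e_1,\dots,e_l$ of a given $B$ by their classes yields a pattern in $\mathcal P$. Here $l\ge1$ and $|B|\le m$.

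By (D1) and (D2), a false assertion stays false. Its *lifetime* $\ell(\alpha)$ is the first $n$ at which the assertion $\alpha$ is false. We write $\ell(x)$ for the lifetime of "$x$ is live". In particular, no stage occurs twice in a shape.

**Theorem 4.** *Let $\Gamma$ be a diary on $K$, let $\Sigma$ be a finite set of shapes, and let $\chi$ be a finite colouring of the finite subsets of $K$. There is an increasing embedding $f:K\to K$ such that $\chi(f(A))$ depends only on $\mathrm{sh}_\Gamma(A)$ whenever this shape lies in $\Sigma$.*

*Proof.* **Positions.** A *position* at a stage of a diary on $D$ is a triple $p=(X,h,t)$. Here $X$ is a finite initial segment of $K$, $h:D\setminus Z\to X$ is a map, and $t$ is a realization over $X$ of the state of the stage. We regard the vertices of $D$ as distinct from those of the target $K$.

A position and a step from its stage determine an $X$-configuration $c(p)=(Y,S',t')$, where $Y=Z\setminus Z'$. If $Y=\emptyset$, put $t'=t\pi$. This is a realization by (D2).

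If $Y=\{x\}$, give $X\cup\{x\}$ the structure $X*_t(\emptyset+x)$, which lies in $\mathcal K$ by (D4). Let $t'$ assign to the class of $e$ the union of:

- the link $t([e])$;
- the facts of $D$ with support $xe$;
- the link $t([xe])$, if $xe$ is a cell.

In the last two items $x$ is now regarded as a parameter. By (D1) and (D3), $t'$ is well defined, and
$$(X\cup\{x\})*_{t'}P=X*_t(P+x).$$
If $P\in\mathcal P'$ has fewer than $m$ vertices, this structure lies in $\mathcal K$ by (D4). If $P$ has $m$ vertices, a forbidden substructure would omit either $x$ or a vertex of $P$. The first possibility contradicts (D2), and the second contradicts the preceding case. So $t'$ is a realization.

An outcome $o=(g,X',s)$ of $c(p)$ gives the position $p\cdot o=(X',h\cup g|_Y,s)$ at the next stage.

These definitions commute with restriction to $A\subseteq D$. Namely, the configuration $c(p|_A)$ for the restricted step is a subconfiguration of $c(p)$, and
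$$(p\cdot o)|_A=(p|_A)\cdot j^*o,\tag{1}$$
where $j$ is the inclusion. When $Y=\{x\}$ and $x\notin A$, this holds because deleting from $t'$ the facts that mention $x$ leaves $t\pi$.

**The colour of a shape.** Fix $\sigma\in\Sigma$, with stages $\sigma_0,\dots,\sigma_k$. At a position $p$ at $\sigma_i$, write $c^0(p)$ for the configuration of the idle step. If $i<k$, write $c^1(p)$ for the configuration of the step to $\sigma_{i+1}$.

Define functions $\varphi_i,\psi_i$ on the positions at $\sigma_i$ by
$$\varphi_k(X,h,t)=\chi(\operatorname{im}h),\qquad \varphi_i(p)=\lim_{o\to c^1(p)}\varphi_{i+1}(p\cdot o)\quad(i<k),$$
$$\psi_i(p)=\lim_{o\to c^0(p)}\varphi_i(p\cdot o).$$
Let $v_\sigma$ be the value of $\psi_0$ at the *empty position*, in which $X$, $h$ and all links are empty. Call a position $p$ at $\sigma_i$ *good* if $\varphi_i(p)=\psi_i(p)=v_\sigma$.

Let $p$ be a position at $\sigma_i$, and let $\varepsilon\in\{0,1\}$ with $i+\varepsilon\le k$. By (U2),
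$$\lim_{o\to c^\varepsilon(p)}\psi_{i+\varepsilon}(p\cdot o)=\lim_{o\to c^\varepsilon(p)}\varphi_{i+\varepsilon}(p\cdot o).$$
The right side is $\psi_i(p)$ if $\varepsilon=0$, and $\varphi_i(p)$ if $\varepsilon=1$. So, for either step, almost every outcome takes a good position to a good position. Likewise, almost every outcome of the idle step takes the empty position to a good one.

**The construction.** We may assume $\Gamma_0=\Gamma_1$. Let $p_0$ be the empty position at $\Gamma_0$. We choose positions $p_{n+1}=p_n\cdot o_n$ so that $p_{n+1}|_A$ is good for every $A$ with shape in $\Sigma$.

For one such $A$, the restricted step is either idle or the next step of its shape. By the preceding paragraph, (1) and (U1), the suitable outcomes form a set in $U_{c(p_n)}$. This set depends only on:

- the shape $\sigma$ of $A$ and the index $i$ of its new stage;
- the set $A\setminus Z_{n+1}$;
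- the map from the sorts of $\sigma_i$ to those of $\Gamma_{n+1}$.

There are finitely many possibilities for these data. Hence one outcome $o_n$ works for all $A$.

Write $p_n=(X_n,h_n,t_n)$ and $f=\bigcup_nh_n$. The map $f$ is increasing, since each new value lies outside the initial segment $X_n$ containing the earlier values.

Let $N_n$ be the disjoint union of the structures $X_n$ and $Z_n$, with $t_n([e])$ copied onto every cell $e$ of $Z_n$. Then $N_0=K$. By the definitions of $t'$ and of an outcome, $N_n$ embeds in $N_{n+1}$ by sending the vertex of $Z_n\setminus Z_{n+1}$, if there is one, to its $f$-image and fixing everything else. Thus $h_n\cup\mathrm{id}_{Z_n}$ embeds $K$ in $N_n$ for all $n$. It follows that $f$ is an embedding.

Finally, let $A$ have shape $\sigma\in\Sigma$. For large $n$, the position $p_n|_A$ is a good position at the last stage of $\sigma$. Hence $\chi(f(A))=v_\sigma$. ∎

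**Corollary 5.** *For every diary $\Gamma$ on $K$, the degree $\mathrm{BRD}(A)$ is at most the number of $\Gamma$-shapes of embeddings $A\to K$.*

*Proof.* Assume this number is finite. Given a colouring of embeddings, colour each copy of $A$ by the list of colours of the embeddings onto it, indexed by the orders they induce on $A$. Apply Theorem 4. ∎

## 4. Profiles and the proof of Theorem B(1)

### The standard diary

Fix a computable linear order on the isomorphism types of finite ordered structures. Let $X\subseteq D$ be finite, and let $A\subseteq D$ lie above $X$. We define a stage $\mathrm{st}(A/X)$ with live set $A$.

To a cell $e\subseteq A$ associate the sequence of ordered isomorphism types of the structures $z\cup e$, where $z$ runs through the subsets of $X$ in colexicographic order. Compare cells by comparing these sequences lexicographically. Two cells are then equivalent exactly when they have the same type over $X$. If they are inequivalent, the first $z$ distinguishing them is minimal under inclusion, so $|z|<r$.

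Each class has an actual link over $X$, and we write $X*P$ for the structure formed using these links. A pattern $P$ belongs to the stage if $X*P\in\mathcal K$ and each labelled cell is increasingly isomorphic to the cells in its label. In that case each labelled cell of $X*P$ has the same type over $X$ as the cells in its label, because all its faces carry the correct links.

The *standard diary* of $D$ has stages $\mathrm{st}(D_{\ge n}/D_{<n})$. Conditions (D1)–(D3) are immediate. Condition (D4) follows from $X*(P+x)=(X\cup\{x\})*P$ and the preceding remark on types. The restriction of this diary to $A$ has stages $\mathrm{st}(A_{\ge n}/D_{<n})$.

Let $\Delta$ be the standard diary of $K$.

**Lemma 6.** *Let $X,A\subseteq K$, with $X$ finite and $A$ above $X$. A pattern $P=(B,\lambda)$ over the sorts of $\mathrm{st}(A/X)$ belongs to this stage if and only if some embedding $g:B\to K\setminus X$ gives every labelled cell the type over $X$ specified by its label.*

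*Consequently, if all $\rho(d)$ are finite, then $\Delta$ has finitely many shapes of each size.*

*Proof.* If $P$ belongs to the stage, embed $X*P$ in $K$ over $X$.

Conversely, suppose $g$ exists. Then the labelled cells have the correct isomorphism types. A forbidden $F\subseteq X*P$ must meet $X$, so every cell of $F\cap B$ is labelled, by Observation 1. A fact meeting $X$ has fewer than $r$ vertices outside $X$. Hence $\mathrm{id}_X\cup g$ embeds $F$ in $K$, which is impossible.

For finite $A$, the stage $\mathrm{st}(A/X)$ is therefore determined by its preorder and by the profile of the increasing enumeration of $A$ over $X$. The last assertion follows because no stage occurs twice in a shape. ∎

### A lower bound

The next argument adapts Sauer's use of ages to construct unavoidable colourings [12].

**Lemma 7.** *We have $\rho(d)\le\sum_A\mathrm{BRD}(A)$, where $A$ ranges over the finitely many members of $\mathcal K$ with vertex set $\{0,\dots,d\}$.*

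*Proof.* Let $\Pi$ be the profile of a $d$-tuple $\bar a$ over $X$, and let $K'$ be a copy of $K$ in $K$. We claim that there are $b\in K'$ and a tuple $\bar a'$ in $K'$ above $b$ whose profile over $K_b$ is $\Pi$.

We may assume $X\subseteq K'$. Choose $b\in K'$ above $X$, and let $\Pi_0\subseteq\Pi$ be finite. Let $M$ be the free amalgam over $X$ of $X\cup\bar a$ and of one witness $X\cup g(B)$ for each test in $\Pi_0$. Order $M\setminus X$ so that $\bar a$ and each $B$ keep the order of their indices.

Apply Lemma 2 repeatedly to configurations without sorts. This gives $M'\in\mathcal K$ extending $X$, with $M'\setminus X$ ordered, which has the following property. Whenever the cells of $M'\setminus X$ are coloured by types over $K_b$, there is an ordered copy of $M$ over $X$ in which cells with the same type over $X$ have the same colour.

Embed $M'$ in $K'$ over $X$, with $M'\setminus X$ above $b$. Colour each cell, listed in the order of $M'$, by its actual type over $K_b$. In the resulting copy of $M$, the image $\bar a'$ of $\bar a$ passes all tests of $\Pi_0$ over $K_b$. It also has the same type over $X$ as $\bar a$.

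There are only finitely many types of $d$-tuples over $K_b$. So one such $\bar a'$ passes all tests of $\Pi$ over $K_b$. It passes no others, since a test passed over $K_b$ is passed over $X$. This proves the claim.

Given $N$ distinct profiles, colour an injective tuple $(b,\bar a)$ by the profile of $\bar a$ over $K_b$ if $\bar a$ is above $b$ and this profile is one of the $N$. Give all other tuples an extra colour. Treating the structures $A$ one at a time, we find a copy of $K$ with at most $\sum_A\mathrm{BRD}(A)$ colours. By the claim, it has at least $N$. ∎

### Big Ramsey structures

We follow the recurrence argument of Hubička and Zucker [11] and its extension to infinitely many arities by Hu [9].

Let $\Gamma$ be a diary on $K$ with finitely many shapes of each size. For an increasing self-embedding $\eta$ of $K$, let $\Gamma^\eta$ be the restriction of $\Gamma$ to $\eta(K)$, transported back to $K$.

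Call $\Gamma$ *$k$-minimal* if every $\Gamma^\eta$ has the same set of shapes of size at most $k$ as $\Gamma$. By finiteness, some $\Gamma^\eta$ is $k$-minimal. If $\Gamma$ is $k$-minimal, so is every $\Gamma^\eta$.

**Lemma 8.** *Let $\Gamma$ be $k$-minimal. Every copy of $K$ in $K$ contains the image of an increasing self-embedding that preserves the shapes of all sets of size at most $k$. If $|A|\le k$, then the embeddings $A\to K$ have exactly $\mathrm{BRD}(A)$ shapes, and all of them occur in every copy of $K$.*

*Proof.* By free amalgamation, every one-point extension in $\mathcal K$ of a finite substructure of the copy has infinitely many realizations in the copy. Hence the copy contains the image of an increasing self-embedding $\eta$.

Apply Theorem 4 to the colouring $E\mapsto\mathrm{sh}_\Gamma(\eta(E))$ of sets of size at most $k$, obtaining $f$. Then $\eta f$ induces a well-defined map from the finite set of shapes of size at most $k$ to itself. By minimality this map is onto, so it is a permutation. A suitable positive power of $\eta f$ induces the identity, and its image lies in $\eta(K)$.

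Thus every shape of an embedding of $A$ occurs in every copy of $K$. This gives the lower bound on $\mathrm{BRD}(A)$, and Corollary 5 gives the upper bound. ∎

*Proof of Theorem B(1).* A big Ramsey structure gives finite degrees by definition. Finite degrees give $\rho(d)<\infty$ by Lemma 7.

Suppose all $\rho(d)$ are finite. By Lemma 6, $\Gamma^{(0)}=\Delta$ has finitely many shapes of each size. Given a $k$-minimal diary $\Gamma^{(k)}$, choose $\eta$ such that $(\Gamma^{(k)})^\eta$ is $(k+1)$-minimal. By Lemma 8, there is an increasing $g$ with image in $\eta(K)$ that preserves $\Gamma^{(k)}$-shapes of size at most $k$. Put $\Gamma^{(k+1)}=(\Gamma^{(k)})^g$. This diary is $(k+1)$-minimal, and it gives each set of size at most $k$ the same shape as $\Gamma^{(k)}$ does.

Expand $K$ by relations recording, for every $k$, the $\Gamma^{(k)}$-shapes of increasing $k$-tuples. The expansion induced by an embedding of a $k$-element structure determines, and is determined by, the $\Gamma^{(k)}$-shape of that embedding. By Lemma 8, this expansion is a big Ramsey structure. ∎

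## 5. Proof of Theorem A

In this section $\mathcal F$ and $m$ are finite. Each finite ordered structure then carries finitely many stages, and hence finitely many shapes. These can be listed effectively. Corollary 5, applied to $\Delta$, gives finite big Ramsey degrees.

### A strong big Ramsey structure

There are finitely many forms of assertions. Each is a statement about a tuple of at most $w$ vertices, for some computable $w\ge2r$.

Let $L^*$ consist of $L$, the order $<$, and relations expressing $\ell(\alpha)=0$ and $\ell(\alpha)\le\ell(\beta)$ for all forms of assertions $\alpha,\beta$. This is a finite language with arities at most $2w$. A diary $\Gamma$ defines an $L^*$-structure $\langle\Gamma\rangle$. The structure induced on a finite set and the shape of that set determine each other.

Choose $\theta$ such that $\Gamma=\Delta^\theta$ is $2w$-minimal. By Lemma 8, every copy of $K$ contains a copy of $\langle\Gamma\rangle$. So $\Gamma$ is $k$-minimal for all $k$, and $\langle\Gamma\rangle$ is a big Ramsey structure.

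To see that it is strong, take a 2-colouring of $\mathrm{Emb}(A^*,\langle\Gamma\rangle)$, and let $A$ be the $L$-reduct of $A^*$. Colour the other embeddings of $A$ by their shapes. There are now $\mathrm{BRD}(A)+1$ colours, so some copy of $K$ omits one. Every shape occurs in that copy, so the omitted colour is one of the original two. That copy contains the required copy of $\langle\Gamma\rangle$.

For the algorithm, we search through the diaries that are quantifier-free definable in $\langle\Delta\rangle$. The next three lemmas make this search effective.

### Recognizing diaries

Call an $L^*$-expansion $M$ of $(K,<)$ *local* if each of its substructures with at most $3w$ vertices comes from a diary on that finite set. In a local $M$, comparison of lifetimes is a total preorder on the assertions. We continue to write $\ell(\alpha)$ for the class of $\alpha$.

For cells $e,e'$ above a vertex $x$, write $e\,E_x\,e'$ if both $e\preceq e'$ and $e'\preceq e$ have lifetime greater than $\ell(x)$. By locality, $E_x$ is an equivalence relation.

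**Lemma 9.** *A local $M$ comes from a diary on $K$ if and only if every $E_x$ has finitely many classes.*

*Proof.* In a diary, $E_x$ is the equivalence relation of the first stage at which $x$ is not live. This proves necessity.

Conversely, for each vertex $y$ fix representatives of the $E_y$-classes. Let $R_y$ be the finite set consisting of these representatives $e$, the sets $ye$ that are cells, and $\{y\}$. Every cell with minimum at least $y$ has an evident replacement in $R_y$. Consider a diary inducing a substructure of $M$ that contains $y$, a cell and its replacement. By (D1) and (D3), the two cells are equivalent in this diary as long as $y$ is live.

Let $\alpha$ be an assertion with $\ell(\alpha)\le\ell(x)$. Let $y\le x$ be least with $\ell(\alpha)\le\ell(y)$. No assertion outlives its vertices, so all vertices of $\alpha$ are at least $y$. Replace its cells by their replacements in $R_y$, obtaining $\alpha'$. Locality, applied to $y$ and the vertices of $\alpha$ and $\alpha'$, gives
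$$\ell(\alpha)=\min(\ell(\alpha'),\ell(y)).$$
So there are only finitely many lifetimes below $\ell(x)$. The lifetimes of vertices are cofinal, so we can number the nonzero lifetimes $1,2,\dots$ in increasing order.

Declare $\alpha$ true at time $n$ if $\ell(\alpha)>n$. On every set of at most $3w$ vertices, this gives the shape prescribed by $M$, with repetitions. Apart from finiteness and $\bigcap_nZ_n=\emptyset$, every instance of the conditions on stages and diaries involves at most $3w$ vertices, and therefore holds. This includes the condition that membership of a pattern does not depend on the cells representing its labels.

Finally, each vertex has finite lifetime, and a stage with least live vertex $y$ has at most $|R_y|$ classes. ∎

### Computing the standard shapes

So far the enumeration of $K$ was arbitrary. We now choose it with the following property.

**(E)** Let $H\in\mathcal K$ have vertex set $\{0,\dots,l-1\}$ and extend $K_n$. For arbitrarily large $N$, the *shift* that fixes $K_n$ and translates $[n,l)$ onto the *block* $[N,N+l-n)$ is an embedding $H\to K$, and no edge of $K_{N+l-n}$ meets both this block and the *gap* $[n,N)$.

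To obtain such an enumeration, add blocks by free amalgamation, treating each pair $(n,H)$ infinitely often. The result has the extension property, so it is isomorphic to $K$.

We use the following observation.

**(G)** Let $A$ lie above $X=X_0\sqcup G$, and suppose no edge of $X\cup A$ meets both $G$ and $A$. Then $\mathrm{st}(A/X)=\mathrm{st}(A/X_0)$.

Indeed, the first set distinguishing two cells avoids $G$, and $X*P$ is the free amalgam of $X$ and $X_0*P$ over $X_0$. In particular, the shifts in (E) preserve standard shapes.

**Lemma 10.** *The finite substructures of $\langle\Delta\rangle$ of any given size can be listed effectively, up to isomorphism.*

*Proof.* By (E) with $n=0$, the standard shape of any subset of a finite ordered member of $\mathcal K$ occurs in $\Delta$. It suffices to show that the shape of a finite $A\subseteq K$ can be computed inside a substructure $H\supseteq A$ whose size is computably bounded in terms of $|A|$.

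Put the following vertices in $H$, in addition to $A$.

- For each pair of cells of $A$, include the first set $z$ below both that distinguishes them, if there is one.
- For each pattern assertion about $A$, consider the first time $n$ at which it is false. If it fails because $K_n*P\notin\mathcal K$, include the vertices in $K_n$ of one forbidden substructure.

Each item adds at most $\max(r,m)$ vertices.

For every $n$, the stages $\mathrm{st}(A_{\ge n}/K_n)$ and $\mathrm{st}(A_{\ge n}/H_{<n})$ have the same preorder, by the first item. A pattern belonging to the first stage belongs to the second, since $\mathcal K$ is hereditary. A pattern not belonging to the first either has a labelled cell of the wrong isomorphism type, or is excluded from the second by a substructure kept in the second item. So the two stages are equal. ∎

### Deciding finiteness

A *rule* $\Phi$ assigns a quantifier-free $L^*$-formula to each symbol of $L^*\setminus(L\cup\{<\})$. Evaluating these formulas in $\langle\Delta\rangle$ gives an expansion $M_\Phi$ of $(K,<)$. Up to logical equivalence there are finitely many rules, and they can be listed.

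**Lemma 11.** *Suppose $M_\Phi$ is local. Its relations $E_x$ all have finitely many classes if and only if the following holds.*

**(C)** *If cells $e,e'$ above $x$ have the same type over $K_{x+1}$ and $\mathrm{sh}_\Delta(xe)=\mathrm{sh}_\Delta(xe')$, then $e\,E_x\,e'$.*

*Proof.* There are finitely many such types and shapes, so (C) is sufficient.

Conversely, let $x,e,e'$ satisfy the hypothesis of (C). Put $n=x+1$, and choose $l$ above $e\cup e'$. Let $s_0$ be the identity on $K_l$, with block $W_0=[n,l)$. By (E), choose shifts $s_1,s_2,\dots$ of $K_l$ over $K_n$, with blocks $W_0<W_1<W_2<\cdots$.

We claim that, for $i<j$ and $u,v\in\{e,e'\}$, the $\Delta$-shape of $\{x\}\cup s_i(u)\cup s_j(v)$ depends only on $u$.

Consider first the stages up to and including the first one at which no vertex of $s_i(u)$ is live. By (G), they can be computed inside $K_n\cup W_i\cup s_j(v)$. This ordered structure is the free amalgam of $K_l$ and $K_n\cup v$ over $K_n$, with the copy of $v$ placed last. It does not depend on $i$, $j$ or $v$, because $e$ and $e'$ have the same type over $K_n$.

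From then on, only vertices of $s_j(v)$ are live. By (G), the remaining stages are, up to repetition, the stages of $\mathrm{sh}_\Delta(xv)$ at which $x$ is not live. These are the same for $v=e$ and $v=e'$. This proves the claim.

Since $\Phi$ is quantifier-free, the truth of $s_i(u)\,E_x\,s_j(v)$ for $i<j$ depends only on $u$. If $E_x$ has finitely many classes, then for each $u$ there are $i<j$ with $s_i(u)\,E_x\,s_j(u)$. So the relation holds in all cases. In particular, $e\,E_x\,s_1(e)$ and $e'\,E_x\,s_1(e)$, whence $e\,E_x\,e'$. ∎

### The algorithm

Call $\Phi$ *admissible* if $M_\Phi$ is local and satisfies (C). Both conditions concern only substructures of $\langle\Delta\rangle$ with at most $3w$ vertices. For (C), note that the shape of $xe\cup e'$ records whether $e$ and $e'$ have the same type over $K_{x+1}$.

By Lemma 10, admissibility is decidable. For the same reason, we can compute the number $n_\Phi(A)$ of expansions of $A$ that embed in $M_\Phi$. We claim that
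$$\mathrm{BRD}(A)=\min\{n_\Phi(A):\Phi\text{ is admissible}\}.\tag{2}$$

If $\Phi$ is admissible, then $M_\Phi$ comes from a diary, by Lemmas 9 and 11. So $\mathrm{BRD}(A)\le n_\Phi(A)$ by Corollary 5.

For the converse, let $\Delta^\theta$ be $2w$-minimal as above. Apply Theorem 4 to the diary $\Delta$ and the colouring $E\mapsto\mathrm{sh}_\Delta(\theta(E))$ of sets of size at most $2w$, obtaining $f$. On each such set, the structure induced by $\langle\Delta\rangle$ determines the structure induced by $\langle\Delta^{\theta f}\rangle$. Hence $\langle\Delta^{\theta f}\rangle=M_\Phi$ for some rule $\Phi$.

This rule is admissible by Lemmas 9 and 11. The diary $\Delta^{\theta f}$ is $k$-minimal for all $k$, so $n_\Phi(A)=\mathrm{BRD}(A)$ by Lemma 8. This proves (2) and Theorem A. ∎

## 6. Infinitely many constraints

### Proof of Theorem B(2)

One direction is Theorem A. For the other, suppose $K$ has a big Ramsey structure in a finite relational language with arities at most $a$. Counting structures in this language on $d+1$ vertices and applying Lemma 7 gives
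$$\rho(d)\le2^{O(d^a)}.\tag{3}$$

Let $F$ be a minimal structure outside $\mathcal K$, with vertex set $\{0,\dots,k\}$ and $k\ge r$. We show that $k\le a(r-1)$. This suffices, because the minimal structures outside $\mathcal K$ define $\mathcal K$ and are isomorphic to members of $\mathcal F$.

Fix $n$ and a set $H\subseteq[n]^k$. Let $X=\{v_T:T\in H\}$. For $u\subseteq[k]$ and $\tau:u\to[n]$, define a structure $N_\tau$ on $X\sqcup u$. Start with $F|_u$. Attach each $v_T$ freely over $\{i\in u:T(i)=\tau(i)\}$, in the way that $0$ is attached to this set in $F$.

All the $N_\tau$ induce the same structure on $X$. Unless $\tau\in H$, the structure $N_\tau$ is an iterated free amalgam of proper substructures of $F$, so it lies in $\mathcal K$.

Freely amalgamate over $X$ all the $N_\tau$ for which $u$ is a cell, and embed the result in $K$. List the vertices outside $X$ as a tuple $\bar a$, in an order that is independent of $H$ and increasing on each copy of $u$. Its length is $d=O(n^{r-1})$.

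For $T\in[n]^k$, consider the test with $B=F|_{[k]}$ in which each cell $u$ is sent to its copy in $N_{T|_u}$. If $T\notin H$, then $N_T$ witnesses that $\bar a$ passes this test. If $T\in H$, a witness together with $v_T$ would be a copy of $F$, so $\bar a$ fails it.

Different sets $H$ therefore give different profiles, and $\rho(d)\ge2^{n^k}$. Comparing with (3) as $n\to\infty$ gives $k\le a(r-1)$. ∎

### Proof of Theorem C

Take $r=2$ and $m=\infty$, and call the two relations red and blue. For $n\ge3$, let $T_n$ have vertex set $(\mathbb Z/n)^2$. Colour the edges of the toroidal grid red, and colour all other pairs of distinct vertices blue.

Each $T_n$ is irreducible. None embeds in another, because a connected 4-regular graph has no nonempty proper 4-regular subgraph.

**Claim.** *Suppose $T_n$ is partitioned as $V\sqcup W$, and the vertices of $W$ realize at most $d$ types over $V$. Then $\min(|V|,|W|)\le16d^2$.*

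A type with a red neighbour in $V$ is realized at most four times. So at most $4d$ vertices of $W$ have a red neighbour in $V$.

Call a row or column *mixed* if it meets both $V$ and $W$. Each mixed row or column contains one of these vertices. Hence there are at most $4d$ mixed rows and at most $4d$ mixed columns.

If $n\le4d$, the claim is trivial. Otherwise there are unmixed rows and unmixed columns. They all lie on the same side of the partition, since every row meets every column. The other side lies in the intersection of the mixed rows with the mixed columns. This proves the claim.

Now let $\mathcal F\subseteq\{T_n:n\ge3\}$, and put $C=16d^2$. Consider a $d$-tuple $\bar a$ over $X$ and a test $(B,\mu)$. Form $X*B$ by joining each vertex in the domain of $\mu$ to $X$ as the corresponding $a_i$ is joined, and joining no other vertex of $B$ to $X$. By the proof of Lemma 6, the test is passed exactly when the corresponding one-vertex structures agree and $X*B\in\mathcal K$.

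If a copy of $T_n$ in $X*B$ meets $X$, then all its vertices in $B$ lie in the domain of $\mu$. They therefore realize at most $d$ types over $X$. By the claim, every copy of $T_n$ in $X*B$ has at most $C$ vertices in $B$ or at most $C$ vertices in $X$.

Consequently, $\bar a$ passes the test over $X$ if and only if both of the following hold:

- it passes over $X$ every restriction of the test to at most $C$ vertices;
- it passes the whole test over every $X'\subseteq X$ with $|X'|\le C$.

The profile is thus determined by its tests with at most $C$ vertices, together with the set of isomorphism types of the pairs $(X',\bar a)$ with $|X'|\le C$. For fixed $d$ there are finitely many possibilities for these data. So $\rho(d)<\infty$, and Theorem B(1) gives finite big Ramsey degrees. ∎

By Theorem B, the infinite subfamilies of $\{T_n:n\ge3\}$ give continuum many binary free amalgamation classes that have a big Ramsey structure but have none in a finite relational language.

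Our results do not cover irreducible constraints that fail to be $r$-irreducible. In particular, they do not decide the case of 3-uniform hypergraphs omitting the hypergraph with four vertices and three edges [10, Question 8.20].

## References

1. A. Aranda, S. Braunfeld, D. Chodounský, J. Hubička, M. Konečný, J. Nešetřil, A. Zucker, *Type-respecting amalgamation and big Ramsey degrees*, Eurocomb 2023; arXiv:2303.12679.
2. M. Balko, D. Chodounský, N. Dobrinen, J. Hubička, M. Konečný, L. Vena, A. Zucker, *Exact big Ramsey degrees for finitely constrained binary free amalgamation classes*, J. Eur. Math. Soc. 28 (2026); arXiv:2110.08409.
3. M. Balko, D. Chodounský, J. Hubička, M. Konečný, L. Vena, *Big Ramsey degrees of 3-uniform hypergraphs are finite*, Combinatorica 42 (2022); arXiv:2008.00268.
4. S. Braunfeld, D. Chodounský, N. de Rancourt, J. Hubička, J. Kawach, M. Konečný, *Big Ramsey degrees and infinite languages*, arXiv:2301.13116.
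5. R. Coulson, N. Dobrinen, R. Patel, *Fraïssé structures with SDAP⁺, Part I: Indivisibility*, 2022.
6. N. Dobrinen, *The Ramsey theory of Henson graphs*, J. Math. Log. 23 (2023); arXiv:1901.06660.
7. D. M. Evans, J. Hubička, J. Nešetřil, *Ramsey properties and extending partial automorphisms for classes of finite structures*, arXiv:1705.02379.
8. N. Hindman, D. Strauss, *Algebra in the Stone–Čech Compactification*, 2nd ed., de Gruyter, 2012.
9. Y. Hu, *Big Ramsey degrees and structures in relational languages*, arXiv:2610.25715.
10. J. Hubička, M. Konečný, *Twenty years of Nešetřil's classification programme of Ramsey classes*, arXiv:2501.17293.
11. J. Hubička, A. Zucker, *A survey on big Ramsey structures*, arXiv:2407.17958.
12. N. Sauer, *Canonical vertex partitions*, Combin. Probab. Comput. 12 (2003).
13. A. Zucker, *Big Ramsey degrees and topological dynamics*, Groups Geom. Dyn. 13 (2019).
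14. A. Zucker, *On big Ramsey degrees for binary free amalgamation classes*, Adv. Math. 408 (2022).
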